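# Mixtures of spherical Gaussians with arbitrary variances can be learned in polynomial time, but not properly

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn every mixture of $k$ spherical Gaussians in $\mathbb R^d$ to total variation error $\varepsilon$ in time $\mathrm{poly}(d,k,1/\varepsilon)$. The weights, means and individual variances are unknown and unrestricted. Polynomial time was previously known when all variances are equal. Our hypothesis is not a mixture of spherical Gaussians, and we prove that this is unavoidable unless $\mathrm{NP}=\mathrm{RP}$.

## 1. Introduction

We observe independent samples from
$$p=\sum_{i=1}^k w_i\,N(\mu_i,\sigma_i^2I_d),\qquad \sigma_i>0, \tag{1}$$
and want a distribution within total variation distance $\varepsilon$ of $p$. Polynomially many samples suffice [1]. The question is whether time $\mathrm{poly}(d,k,1/\varepsilon)$ suffices. For general covariances there is strong evidence that it does not [2, 3].

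### Previous results

**Equal variances.** Diakonikolas and Kane [4] obtained time $\mathrm{poly}(dk/\varepsilon)+(k/\varepsilon)^{O(\log^2k)}$. Building on Liu and Li [5], they later obtained polynomial time when the means lie in a ball of radius $O(\sqrt{\log k})$ [6]. In November 2026, Do and Dao [7] removed the radius restriction. Their theorem requires one common variance, which may be unknown.

**Unequal variances.** Polynomial time was known under extra hypotheses, such as well-separated means [8] or linearly independent means [9]. Without such hypotheses, the available algorithms are those for axis-aligned or general covariances [10, 11, 12], whose exponents grow at least linearly in $k$. I know of no previous bound subexponential in $k$.

**Proper learning.** For equal variances, one can output a $k$-component mixture in time $\mathrm{poly}(d)(k/\varepsilon)^{O(k^2)}$ [13]; see [14] for sharp rates at fixed $k$. The algorithm of [4] outputs a larger mixture in quasi-polynomial time. The polynomial-time learners of [6, 7] do not output mixtures.

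### New results

**Theorem 1.** There is a randomized algorithm that, given $d$, $k$, $\varepsilon\in(0,1/2)$ and samples from any mixture (1), uses $\mathrm{poly}(d,k,1/\varepsilon)$ samples and operations and, with probability at least $1-\varepsilon$, outputs a function $h\ge0$ with $\|h-p\|_1\le\varepsilon$. One can evaluate $h$ in polynomial time and sample from $h/\int h$ in expected polynomial time.

Theorem 1 uses the real-arithmetic model, with elementary functions, Gaussian random numbers and polynomial-cost Hermitian eigendecomposition. The exponent is a large absolute constant.

**Theorem 2.** Suppose a randomized Turing machine, given samples from any mixture (1) with all $\sigma_i=1$ and $|\mu_i|\le1$, runs in time $\mathrm{poly}(d,k,1/\varepsilon)$ and with probability $2/3$ lists the parameters of a mixture of spherical Gaussians within total variation distance $\varepsilon$. The output may have any number of components and any variances. Then $\mathrm{NP}=\mathrm{RP}$.

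The reduction uses inverse-polynomial $\varepsilon$. It depends on the learner's exponent, so it is consistent with the quasi-polynomial algorithm of [4].

### Method and credit

González-Sanz, Mordant, Samperio and Sen [15] recover the polynomials vanishing on a latent set by debiasing the moment matrix of noisy data and thresholding its eigenvalues. A related principle appears in [4]. We apply this idea to the set of means, in logarithmic degree.

Debiasing requires the variance. With unequal variances, each mean remains blurred and the debiased matrix is no longer of low rank. Three ingredients overcome this.

1. We use holomorphic polynomials on $\mathbb R^{2n}=\mathbb C^n$. Their Gaussian means do not depend on the variance.
2. We count large eigenvalues using polynomials that vanish to *high order* at the means. This only requires the variances to be roughly equal, which a distance test can arrange.
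3. We reweight the moment matrix so that distant components cannot spoil the count.

Degree-by-degree compression and the testing of pairs of samples come from [5, 6]. Splitting a Gaussian sample into independent views is data fission [16], which was used for mixtures in [7]. Our weights resemble Tyler's [17], and our hypothesis is a positive semidefinite model as in [18]. Theorem 2 combines Tseitin's parity constraints with secret sharing in the spirit of [19].

## 2. Conventions

Put
$$L=\lceil C_0\log(2dk/\varepsilon)\rceil,\qquad \eta=e^{-L}.$$
The constant $C_0$ is chosen last, and no other constant depends on it. We may therefore assume that $L$ is large and $d,k\le e^{L/10}$.

*Efficient* means using $e^{O(L)}$ samples and operations. An event is *likely* if it has probability at least $1-\mathrm{poly}(d,k,L)\,\eta$. Each step uses fresh samples unless stated otherwise.

Write $\mathcal N(\mu,v)$ for the Gaussian with density proportional to $e^{-|x-\mu|^2/v}$. The components of (1) are $\varphi_i=\mathcal N(\mu_i,v_i)$ with $v_i=2\sigma_i^2$.

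Sections 2–5 take place in $\mathbb C^n$, where $2L\le n\le d$. Let $\xi\sim\mathcal N(0,1)$. The monomials $\xi^\alpha$ are orthogonal, with squared norms $\alpha!$. This gives three facts about holomorphic polynomials $g$ and tensors $T_s$ of order $s$.

- **(F1)** $\mathbb E\,g(z+\sqrt v\,\xi)=g(z)$.
- **(F2)** Say that $g$ *vanishes to order $J$* at $z$ if all its derivatives of order less than $J$ vanish there. In that case, $\mathbb E|g(z+\sqrt v\,\xi)|^2\le v^J\,\mathbb E|g(z+\xi)|^2$ for $0\le v\le1$.
- **(F3)** $\mathbb E\big|\sum_sT_s^*\xi^{\otimes s}\big|^2\le\sum_s s!\,|T_s|^2$.

**Flat sources.** Set $\gamma=(L/n)^{1/4}$. A *$\beta$-flat source* is a probability distribution
$$\sum_j w_j\,\mathcal N(\mu_j,v_j)+\rho$$
with at most $k^2$ components and all $v_j\in[1,1+\gamma]$, where $\rho$ is any positive measure of mass at most $\beta$.

**Chains.** A *chain* is a sequence of matrices
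$$\Gamma_0=1,\qquad \Gamma_s=U_s(\Gamma_{s-1}\otimes I_n)\quad(1\le s\le t),$$
where each $U_s$ has orthonormal rows. Then $\Pi_s=\Gamma_s^*\Gamma_s$ is an orthogonal projection on $(\mathbb C^n)^{\otimes s}$. The *width* is the largest number of rows of any $U_s$.

We store only the $U_s$. The recursions
$$\Gamma_sz^{\otimes s}=U_s(\Gamma_{s-1}z^{\otimes(s-1)}\otimes z),\qquad
\Gamma_sS^{\otimes s}\Gamma_s^*=U_s(\Gamma_{s-1}S^{\otimes(s-1)}\Gamma_{s-1}^*\otimes S)U_s^*$$
take time polynomial in $n$, $t$ and the width. All tensor computations below use these recursions.

## 3. A local norm that is stable under noise

**Lemma 3.** Let $1\le s\le t$ and $S(z)=zz^*+tI$. Let
$$q(z)=c+\operatorname{tr}\big(H\,S(z)^{\otimes s}\big),$$
where $c\ge0$ and $H\succeq0$ are not both zero. For all $z\in\mathbb C^n$, $0\le v\le4$ and $r\in\mathbb R$,
$$\mathbb E\left(\frac{q(z+\sqrt v\,\xi)}{q(z)}\right)^{r}\le e^{(r^2+4|r|)t}.$$

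*Proof.* Let $F=\log q(z+\sqrt v\,\xi)-\log q(z)$.

The derivative of $S$ in direction $y$ is $yz^*+zy^*$. It lies between $\pm|y|t^{-1/2}S$, because $2|x||z^*x|\le t^{-1/2}x^*Sx$ for all $x$. Hence $\log q$ is $\sqrt t$-Lipschitz. Gaussian concentration gives
$$\mathbb Ee^{r(F-\mathbb EF)}\le e^{r^2tv/4}\le e^{r^2t}.$$
It remains to show that $0\le\mathbb EF\le4t$.

Since $S=TT^*$ with $T=[z,\ \sqrt t\,I]$, the function $q$ is a sum of squared moduli of holomorphic polynomials. So $\log q$ is subharmonic on every complex line. The law of $\xi$ is invariant under multiplication by unit scalars, and therefore $\mathbb EF\ge0$.

For the upper bound, apply $\mathcal L=\sum_j\partial_j\bar\partial_j$ to $S^{\otimes s}$. This produces $s$ terms in which one factor $S$ is replaced by $I\preceq S/t$. It also produces $\binom s2$ terms in which a pair of factors is replaced by
$$\sum_j(x_jy_j^*+y_jx_j^*),\qquad x_j=e_j\otimes z,\quad y_j=z\otimes e_j.$$
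This operator is at most
$$\sum_j(x_jx_j^*+y_jy_j^*)=I\otimes zz^*+zz^*\otimes I\preceq (S\otimes S)/t.$$
Thus $\mathcal Lq\le tq$. The heat equation now gives
$$\tfrac{d}{dv}\mathbb Eq(z+\sqrt v\,\xi)=\mathbb E\,\mathcal Lq(z+\sqrt v\,\xi)\le t\,\mathbb Eq(z+\sqrt v\,\xi).$$
Hence $\mathbb Ee^F\le e^{4t}$, and Jensen's inequality finishes the proof. ∎

## 4. The debiased moment matrix

**Proposition 4.** There is an absolute constant $C_1\ge1$ with the following property. Let $t\ge L$ be an integer and let $R\ge\sqrt t$. From an $e^{-C_1t}$-flat source, with $e^{O(t)}$ samples and operations, one can compute a chain of width $e^{O(t)}$ such that, likely,
$$|(I-\Pi_s)\mu_j^{\otimes s}|\le e^{-t}R^s\qquad(0\le s\le t)$$
for every component with $w_j\ge e^{-t}$ and $|\mu_j|\le R$.

Nothing is assumed about the locations of the other components.

*Proof.* Suppose $\Gamma_{s-1}$ has been built. Let $B=\Gamma_{s-1}\otimes I_n$ have $D$ rows. If $D=0$, take the rest of the chain to be empty. Otherwise define
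$$f(z)=R^{-s}Bz^{\otimes s},\qquad Q(z)=R^{-2s}B\,S(z)^{\otimes s}B^*.$$
Then $ff^*\preceq Q$ everywhere, and $Q(z)\preceq2^tI$ when $|z|\le R$.

Let $\tau=e^{-Ct}$, with $C$ fixed in Step 3. We first allow cost $\mathrm{poly}(D)e^{O(t)}$. Step 4 bounds $D$.

**Step 1: choose a weight.** For $A\succeq0$ with $\operatorname{tr}A\le1$, let
$$q_A=1+\operatorname{tr}\big((A+I/D)Q\big).$$
Note that $\operatorname{tr}Q\le Dq_A$. We find $A$ such that, for $X$ drawn from the source,
$$\mathbb E\,[Q(X)/q_A(X)]\preceq3I. \tag{2}$$

Start at $A=0$. Estimate the matrix in (2) to operator-norm error $1/2$. If the estimate has no eigenvalue above $5/2$, stop. Otherwise take a top unit eigenvector $a$, replace $A$ by $(1-\lambda)A+\lambda aa^*$ with $\lambda=1/(2D^2)$, and repeat.

An update multiplies $q_A$ by $1+\lambda y$, where
$$y=\frac{a^*Qa-\operatorname{tr}(AQ)}{q_A}\in[-1,D],\qquad \mathbb Ey\ge1.$$
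Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$, the potential $\mathbb E\log(q_A/q_0)$ increases by at least $1/(4D^2)$. It always lies in $[0,\log(1+D)]$, so there are $\mathrm{poly}(D)$ updates. By Chebyshev's inequality, $\mathrm{poly}(D)/\eta$ samples make it likely that all the estimates are accurate.

Write $q$ for the final $q_A$.

**Step 2: debias.** For each sample $X$, draw independent copies $\xi_0,\xi_1,\xi_2$ of $\xi$ and set
$$Y_l=X+\sqrt3\,\Big(\xi_l-\frac{\xi_0+\xi_1+\xi_2}{3}\Big),\qquad
\Xi=\frac{f(Y_1)f(Y_2)^*+f(Y_2)f(Y_1)^*}{2\,q(Y_0)}.$$

A sample from component $j$ can be written $X=\theta+\xi$, with $\theta\sim\mathcal N(\mu_j,v_j-1)$ independent of $\xi$. A covariance computation shows that, given $\theta$, the $Y_l$ are independent with law $\mathcal N(\theta,3)$. Write $\mathbb E_j$ for expectation under component $j$. By (F1), the Gaussian components contribute to $\mathbb E\,\Xi$ the positive semidefinite matrix
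$$M=\sum_jw_j\,\mathbb E_j\frac{f(\theta)f(\theta)^*}{q(Y_0)}.$$

We have $\|\Xi\|_F^2\le D^2q(Y_1)q(Y_2)/q(Y_0)^2$. Given any value of $X$, each $Y_l$ has law $\mathcal N(X,2)$. Hölder's inequality and Lemma 3 therefore give
$$\mathbb E\big[\|\Xi\|_F^2\mid X\big]\le D^2e^{O(t)}.$$
In particular, $\rho$ contributes at most $e^{-C_1t}De^{O(t)}$ to $\mathbb E\,\Xi$ in norm. Provided this is at most $\tau/2$, an average $\widehat M$ of $D^2e^{O(t)}/\tau^2$ copies of $\Xi$ likely satisfies
$$\|\widehat M-M\|\le\tau. \tag{3}$$

Keep the eigenvectors of $\widehat M$ with eigenvalue greater than $2\tau$. Their conjugate transposes are the rows of $U_s$.

**Step 3: discarded polynomials nearly vanish at the means.** Let $a$ be a unit vector in the span of the discarded eigenvectors, and put $g=a^*f$. By (3), $a^*Ma\le3\tau$.

Suppose $w_j\ge e^{-t}$ and $|\mu_j|\le R$. Then $q(\mu_j)\le1+2^{t+1}$. Under component $j$, the view $Y_0$ has law $\mathcal N(\mu_j,v_j+2)$. By (F1), Cauchy–Schwarz and Lemma 3,
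$$|g(\mu_j)|^2=|\mathbb E_jg(\theta)|^2\le\mathbb E_j\frac{|g(\theta)|^2}{q(Y_0)}\cdot\mathbb E_jq(Y_0)\le\frac{3\tau}{w_j}\,e^{5t}(1+2^{t+1}).$$
Fix $C$ so that this is at most $e^{-3t}$.

Put $r_s=R^{-2s}|(I-\Pi_s)\mu_j^{\otimes s}|^2$. Pythagoras gives
$$r_s=\frac{|\mu_j|^2}{R^2}\,r_{s-1}+|(I-U_s^*U_s)f(\mu_j)|^2\le r_{s-1}+e^{-3t}.$$
Hence $r_s\le te^{-3t}\le e^{-2t}$, as required.

**Step 4: few eigenvectors are kept.** Let $a$ be a unit vector such that $g=a^*f$ vanishes to order $J$ at every $\mu_j$. Put $\psi=a^*Qa$, so that $|g|^2\le\psi$. Apply (F2) to $g^2$ and Lemma 3 to $\psi$:
$$\mathbb E_j|g(\theta)|^4\le\gamma^{2J}\,\mathbb E|g(\mu_j+\xi)|^4\le\gamma^{2J}e^{O(t)}\psi(\mu_j)^2.$$
Cauchy–Schwarz and Lemma 3 for $q$ then give
$$\mathbb E_j\frac{|g(\theta)|^2}{q(Y_0)}\le\gamma^Je^{O(t)}\frac{\psi(\mu_j)}{q(\mu_j)}.$$
In the other direction, Jensen, Cauchy–Schwarz and Lemma 3 give
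$$\mathbb E_j\frac{\psi(X)}{q(X)}\ge\Big(\mathbb E_j\frac{q(X)}{\psi(X)}\Big)^{-1}\ge e^{-O(t)}\frac{\psi(\mu_j)}{q(\mu_j)}.$$
Summing with weights $w_j$ and using (2), we obtain $a^*Ma\le\gamma^Je^{C't}$ for an absolute constant $C'$.

Let $J$ be the least integer with $\gamma^Je^{C't}\le\tau$. Then $\gamma^{-(J-1)}=e^{O(t)}$. Put $x=\gamma^4=L/n\le1/2$. The number of linear conditions imposed by vanishing to order $J$ at one point is at most
$$\#\{\alpha:|\alpha|<J\}\le x^{-(J-1)}\sum_\alpha x^{|\alpha|}=\gamma^{-4(J-1)}(1-x)^{-n}\le\gamma^{-4(J-1)}e^{2L}=e^{O(t)}.$$
By (3), $a^*\widehat Ma\le2\tau|a|^2$ on a subspace of codimension at most $k^2e^{O(t)}$. So at most $e^{O(t)}$ eigenvectors are kept.

This bound does not depend on $D$, $s$ or $C_1$. Thus $D=e^{O(t)}$ at every stage. Finally, choose $C_1$ large enough for the proviso in Step 2. ∎

## 5. From a flat source to a dictionary

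**Lemma 5.** From an $e^{-11C_1L}$-flat source with at most $k$ components, one can efficiently compute a list of points such that, likely, every $\mu_i$ with $w_i\ge\eta/2$ is within $O(\sqrt L)$ of the list.

*Proof.* For independent samples $X,X'$, the law of $(X-X')/\sqrt2$ is an $e^{-10C_1L}$-flat source. Its means are $(\mu_i-\mu_j)/\sqrt2$, with weights $w_iw_j$.

Apply Proposition 4 to this source with $t=10L$ and each radius $R=2^r\sqrt t$, $0\le r\le5L$. From the resulting chains $\Gamma^R$ define
$$q(z)=1+\sum_R\operatorname{tr}\big(\Gamma_t^R\,S(z)^{\otimes t}(\Gamma_t^R)^*\big).$$
The width bound gives $q(0)\le e^{O(t)}t^t$.

Let $\Delta$ be a mean of the difference source with weight at least $e^{-t}$ and $\sqrt t\le|\Delta|\le2\eta^{-3}$. Choose $R$ with $R/2\le|\Delta|\le R$. Then
$$q(\Delta)\ge|\Gamma_t^R\Delta^{\otimes t}|^2\ge|\Delta|^{2t}-e^{-2t}R^{2t}\ge\tfrac12|\Delta|^{2t}. \tag{4}$$

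Draw $N=\lceil\eta^{-2}\rceil$ samples. Likely, all come from Gaussian components of weight at least $\eta^4$. For a pair of them, let $z=(X_l-X_{l'})/\sqrt2$, and let $\Delta$ be its mean given the component labels. By Lemma 3, Markov's inequality and a union bound, likely all pairs satisfy
$$|z-\Delta|\le\eta^{-3},\qquad e^{-6t}\le q(z)/q(\Delta)\le e^{6t}.$$

*Link* a pair if $|z|\le\eta^{-3}$ and $q(z)\le e^{6t}q(0)$. Samples from the same component are linked. A linked pair has $|\Delta|\le2\eta^{-3}$ and $q(\Delta)\le e^{O(t)}t^t$, so (4) gives $|\Delta|=O(\sqrt L)$.

For each sample, output the average of the samples linked to it, including itself. If $w_i\ge\eta/2$, then likely at least $N\eta/4\ge n$ samples come from component $i$. For any one of them, the average is over at least $n$ samples, whose means are all within $O(\sqrt L)$ of $\mu_i$.

It remains to bound the averaged noise. We use $\mathbb P(|\xi|>\sqrt n+u)\le e^{-u^2}$. For a fixed set of $m\ge n$ samples, the averaged noise has norm at most
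$$\sqrt{2/m}\,\big(\sqrt n+\sqrt{2m\log N}\big)=O(\sqrt L),$$
except with probability $N^{-2m}$. There are at most $N^m$ such sets for each $m$, so likely the bound holds for all of them. ∎

A *dictionary* consists of a finite list of Gaussian densities and a vector $u$ of efficiently evaluable complex functions, each of $L^2$ norm at most 1. It *fits* a density $\varphi$ if

1. $\big\||b^*u|-\sqrt\varphi\big\|_2=O(\eta)$ for some vector $b$ with $|b|\le1$, and
2. $\int\varphi^2/\nu\le e^{O(L)}$ for some listed Gaussian $\nu$.

A union of dictionaries fits whatever any of them fits. Given dictionaries on at most three blocks of coordinates, taking all products gives a dictionary that fits the corresponding product densities.

**Lemma 6.** There is an absolute constant $C_2\ge11$ such that the following holds with $\beta=e^{-C_1C_2L}$. Given $v\ge1$ and a $\beta$-flat source with at most $k$ components, one can efficiently build a dictionary that likely fits $\mathcal N(\mu_i,v)$ for every $i$ with $w_i\ge\eta/2$.

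*Proof.* For each point $c$ from Lemma 5, apply Proposition 4 to $X-c$ with $t=C_2L$ and $R=\sqrt t$, where $C_2$ is an integer. Put $z=(x-c)/\sqrt v$. Include the Gaussian $\nu=\mathcal N(c,v)$ and the entries of
$$u(x)=\sqrt{\nu(x)}\,\big(\Gamma_sz^{\otimes s}/\sqrt{s!}\big)_{s=0}^t.$$
By (F3), each entry has norm at most 1.

Take $c$ within $O(\sqrt L)$ of $\mu_i$ and put $m=(\mu_i-c)/\sqrt v$. The density of $\mathcal N(\mu_i,v)$ is
$$\varphi(x)=\nu(x)\,\big|e^{m^*z-|m|^2/2}\big|^2,$$
and $\int\varphi^2/\nu=e^{2|m|^2}=e^{O(L)}$.

The vector $b=e^{-|m|^2/2}\big(\Gamma_sm^{\otimes s}/\sqrt{s!}\big)_{s=0}^t$ has norm at most 1, and
$$b^*u=\sqrt\nu\,e^{-|m|^2/2}\sum_{s\le t}\frac{(\Pi_sm^{\otimes s})^*z^{\otimes s}}{s!}.$$
For large $C_2$ we have $|\mu_i-c|\le R$. Comparing with the Taylor series of $e^{m^*z}$ and using (F3),
$$\big\||b^*u|-\sqrt\varphi\big\|_2^2\le\sum_{s\le t}\frac{e^{-2t}t^s}{s!}+\sum_{s>t}\frac{|m|^{2s}}{s!}\le e^{-t}+2^{-t}e^{2|m|^2}.$$
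This is at most $\eta^2$ when $C_2$ is large. ∎

## 6. Arbitrary variances

Return to the mixture (1). Call $i$ *heavy* if $w_i\ge\eta$. Draw $\lceil\eta^{-2}\rceil$ *initial samples*. Likely, every heavy component appears at least twice.

For two samples from component $i$, the squared difference of their first coordinates has law $v_i\chi_1^2$. It likely lies in $[\eta^2v_i,v_i/\eta]$. Let $\mathcal V$ consist of these squared differences, over all pairs of initial samples, multiplied by all powers of $1+\eta^2$ in $[\eta^3,\eta^{-3}]$. Then $|\mathcal V|=e^{O(L)}$, and each heavy $i$ has some $\tilde v_i\in\mathcal V$ with $|\tilde v_i/v_i-1|\le\eta^2$.

Put $\tilde\varphi_i=\mathcal N(\mu_i,\tilde v_i)$. Pinsker's inequality gives
$$\|\varphi_i-\tilde\varphi_i\|_1=O(\sqrt d\,\eta^2)\le\eta. \tag{5}$$

**Lemma 7.** On a block of $O(L)$ real coordinates, one can efficiently build a dictionary that likely fits the marginal of $\tilde\varphi_i$ for every heavy $i$.

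*Proof.* Work within the block. For each initial sample $c$ and each $v\in\mathcal V$, include $\nu=\mathcal N(c,v)$ and the functions
$$u_\alpha(x)=\sqrt{\nu(x)}\,h_\alpha\big(\sqrt{2/v}\,(x-c)\big),\qquad|\alpha|\le t.$$
Here the $h_\alpha$ are the orthonormal Hermite polynomials. For $t=O(L)$ there are $e^{O(L)}$ of them.

Take $v=\tilde v_i$, and let $c$ be the first initial sample from component $i$. Likely, $m=(\mu_i-c)/\sqrt{2v}$ satisfies $|m|^2=O(L)$. The Hermite generating function gives
$$\sqrt{\tilde\varphi_i}=e^{-|m|^2/2}\sum_\alpha\frac{m^\alpha}{\sqrt{\alpha!}}\,u_\alpha.$$
The coefficient vector has norm 1. Its part with $|\alpha|>t$ has squared norm at most $2^{-t}e^{2|m|^2}$, which is at most $\eta^2$ for a suitable $t=O(L)$. Finally, $\int\tilde\varphi_i^2/\nu=e^{4|m|^2}$. ∎

**Lemma 8.** There is an absolute constant $C_3\ge2$ with the following property. Given two disjoint blocks of $2n$ real coordinates each, with $n\ge C_3L$, the conclusion of Lemma 7 holds on either block.

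*Proof.* We use the first block to select samples whose second block forms a flat source. Let $\beta$ be as in Lemma 6 and put $\delta=\gamma/100$. All distances in this proof are measured in the first block.

The squared distance between independent samples from components $i$ and $j$ has mean
$$E_{ij}=|\mu_i-\mu_j|^2+n(v_i+v_j).$$
Call it *typical* if it is within a factor $e^\delta$ of $E_{ij}$. By Gaussian and chi-square tail bounds, it is atypical with probability at most
$$4e^{-\Omega(\delta^2n)}=4e^{-\Omega(\sqrt{Ln})}.$$
Choose $C_3$ so that this is at most $\beta^7$.

Draw $\lceil\beta^{-3}\rceil$ *pilot* samples. Likely, they include every component of weight at least $\beta^2$. Given an initial sample $X_0$, *accept* a fresh sample $X$ if
$$e^{-2\delta}\le\frac{|X-P|^2}{|X_0-P|^2}\le e^{2\delta}\quad\text{for every pilot }P.$$

Let $X_0$ be the first initial sample from a heavy component $i$. By Markov's inequality, the following is likely: conditional on $X_0$ and the labelled pilots, all distances in this test are typical with probability at least $1-\beta^2$ over $X$.

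Suppose they are typical and $X$ comes from component $j$. If $j=i$, then $X$ is accepted. If $X$ is accepted and $w_j\ge\beta^2$, pilots from components $i$ and $j$ show that
$$E_{ji}/E_{ii},\ \ E_{jj}/E_{ij}\in[e^{-4\delta},e^{4\delta}].$$
Multiplying gives $v_j/v_i\in[e^{-8\delta},e^{8\delta}]$.

The two blocks are independent given the component. So the second block of an accepted sample is a mixture of the original marginals with new weights. The acceptance probability and the new weight of $i$ are both at least $\eta/2$. Components with $v_j/v_i\notin[e^{-8\delta},e^{8\delta}]$ have total new weight at most
$$2(k+1)\beta^2/\eta\le\beta.$$

Divide the second block by $(\tilde v_ie^{-9\delta})^{1/2}$. The remaining variance parameters then lie in $[1,e^{18\delta}]\subseteq[1,1+\gamma]$, so we have a $\beta$-flat source on $\mathbb C^n$. Apply Lemma 6 with $v=e^{9\delta}$ and undo the scaling. The resulting dictionary fits the marginal of $\tilde\varphi_i$.

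We do not know which $X_0$ and $\tilde v_i$ to use. We therefore try all initial samples and all elements of $\mathcal V$, abort runs that exceed the $e^{O(L)}$ budget, and take the union of the dictionaries. Wrong choices only add functions of norm at most 1 and extra Gaussians. ∎

If $\lfloor d/4\rfloor<C_3L$, apply Lemma 7 to all coordinates. Otherwise apply Lemma 8 to two blocks with $n=\lfloor d/4\rfloor$, apply Lemma 7 to the at most three remaining coordinates, and take products. In both cases we efficiently obtain a dictionary on $\mathbb R^d$ that likely fits every heavy $\tilde\varphi_i$.

## 7. Proof of Theorem 1

Let $u$ be the dictionary's vector of $D=e^{O(L)}$ functions, and let $b_i$ be the coefficient vector for heavy $i$. Let $\nu$ be the average of the listed Gaussians. Then $\int\tilde\varphi_i^2/\nu\le K$ for a known $K=e^{O(L)}$.

Put $K'=DK/\eta^2$ and $G=\{x:|u(x)|^2\le K'\nu(x)\}$. Markov's inequality gives $\nu(G^c)\le\eta^2/K$. Cauchy–Schwarz then gives $\tilde\varphi_i(G^c)\le\eta$.

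For $A\succeq0$ with $\operatorname{tr}A\le1$, define
$$h_A=\eta\nu+\mathbf 1_G\,u^*Au.$$
Then $\eta\le h_A/\nu\le1+K'$, so $|\log(h_A/\nu)|=O(L)$.

Let $A_0=\sum_{i\text{ heavy}}w_ib_ib_i^*$ and $h_0=h_{A_0}$. For any density $\varphi$ and any real function $g$,
$$\|g^2-\varphi\|_1\le\|g-\sqrt\varphi\|_2\,\big(2+\|g-\sqrt\varphi\|_2\big). \tag{6}$$
The components that are not heavy have total weight at most $k\eta$. Together with (5) and (6), this gives $\|h_0-p\|_1=O(k\eta)$.

Now minimize the convex function
$$\Phi(A)=\mathbb E_{Y\sim\nu}\frac{h_A(Y)}{\nu(Y)}-\mathbb E_{X\sim p}\log\frac{h_A(X)}{\nu(X)}.$$
One sample from each distribution gives an unbiased gradient of Frobenius norm at most $2K'/\eta$. The domain has diameter at most 2, and projection onto it is computed by an eigendecomposition.

After $T$ steps, averaged projected stochastic gradient descent has expected suboptimality at most the diameter times the gradient bound, divided by $\sqrt T$ [20]. So we efficiently find $\widehat A$ with $\mathbb E\,\Phi(\widehat A)\le\Phi(A_0)+\eta$. Output $h=h_{\widehat A}$.

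The inequality $\log x\le2(\sqrt x-1)$ gives
$$\|\sqrt h-\sqrt{h_0}\|_2^2\le\int\Big(h-h_0+h_0\log\frac{h_0}{h}\Big)\le\Phi(\widehat A)-\Phi(A_0)+O(L)\,\|h_0-p\|_1.$$
Also $\|\sqrt{h_0}-\sqrt p\|_2^2\le\|h_0-p\|_1$. Hence $\mathbb E\|\sqrt h-\sqrt p\|_2^2=O(kL\eta)$.

Choose $C_0$ large. By Markov's inequality, (6) and a union bound over the likely events, $\|h-p\|_1\le\varepsilon$ with probability at least $1-\varepsilon$. The total cost is $e^{O(L)}=\mathrm{poly}(d,k,1/\varepsilon)$.

Finally, $h\le(1+K')\nu$ and $\int h\ge1/2$. So rejection sampling from $\nu$ takes expected polynomial time. ∎

## 8. Proof of Theorem 2

We encode the solutions of an NP-complete problem as means of very small norm. Polynomially many samples then reveal only low-order marginals, which we can simulate without knowing a solution. An accurate mixture nevertheless reveals a solution.

### 8.1 We may assume the output has unit variances

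Pad each sample with independent $N(0,1)$ coordinates, up to dimension $d'=\lceil dk/\varepsilon\rceil^3$, and run the learner. It returns polynomially many components $N(\hat\mu_j,\hat\sigma_j^2I)$. Put $\lambda=\varepsilon/\sqrt d$ and consider the event
$$\min_j|x-\hat\mu_j|^2<(1-\lambda/4)d'\qquad\text{or}\qquad\min_i|x-\mu_i|^2>(1+\lambda/4)d'.$$

For $X\sim N(\mu,\sigma^2I_{d'})$ and fixed $c$, each of the inequalities
$$|X-c|^2\ge(1-\lambda/4)\sigma^2d',\qquad|X-\mu|^2\le(1+\lambda/4)\sigma^2d'$$
fails with probability $e^{-\Omega(\lambda^2d')}$. So for small $\varepsilon$, the event has probability at most $\varepsilon$ under the padded target. It has probability at least $1/2$ under any output component with $|\hat\sigma_j^2-1|>\lambda$. Such components therefore have total weight at most $4\varepsilon$.

Project to $\mathbb R^d$ and reset all variances to 1. The total error is $O(\varepsilon+\lambda\sqrt d)=O(\varepsilon)$. After adjusting $\varepsilon$, we have a polynomial-time learner with unit-variance output. Fix an integer $a$ such that it uses at most $(dk/\varepsilon)^a$ samples.

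### 8.2 Constraints with simulable marginals

Solvability of quadratic equations over $\mathbb F_2$ is NP-complete, since such equations express NAND gates.

**Lemma 9.** Fix $D$. A quadratic system over $\mathbb F_2$ can be transformed in polynomial time into an equisatisfiable system of constraints on at most five bits each. If it is satisfiable, there is a distribution $\pi$ on its solutions whose marginal on any given set of at most $D$ bits can be sampled in polynomial time without knowing a solution.

*Proof.* Replace each variable by the sum of $4D+1$ new bits, its *shares*. Expand each equation as $m_1+\dots+m_N=0$ with $N\ge2$, where each $m_l$ is a constant or a product of at most two shares.

For this equation, build a graph on the pairs $(l,l')$ with $l\ne l'$. For each $l$, join the vertices $(l,\cdot)$ in a path. Also join $(l,l')$ to $(l',l)$. The graph is connected and has maximum degree at most 3.

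Give the first vertex of path $l$ the *charge* $m_l$, and give all other vertices charge 0. Introduce a bit for each edge, and require the edge bits at each vertex to sum to its charge. Each constraint involves at most five bits. On a connected graph, such constraints are solvable exactly when the charges sum to zero. This proves equisatisfiability.

To define $\pi$, fix a solution of the quadratic system. Choose uniform shares with the correct sums, and then choose uniform valid edge bits in each graph.

Suppose the queried bits include a nonempty set $F$ of edges of one graph. Given the shares, their values are uniform among the assignments that extend to a solution. These assignments are described by one linear equation for each component of the graph with $F$ deleted: the bits on edges leaving the component must sum to its charge. The equations sum to $0=0$, so any one of them can be dropped.

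At most $2|F|$ paths contain an endpoint of an edge of $F$. All other paths, if there are any, lie in one component, and we drop its equation. The remaining equations involve at most $4|F|$ shares.

Thus the whole query depends on at most $4D$ shares. These are independent uniform bits, whichever solution was fixed. Sample them, and then sample the queried edge bits by linear algebra. ∎

### 8.3 Simulating samples

Apply Lemma 9 with $D=11a$. Let the resulting system have $d$ bits and $m$ constraints, and write its bits as signs. Suppose it is satisfiable.

The marginals of order at most $D$ are determined by the expectations of fewer than $k=(d+1)^D$ nonconstant monomials. By Carathéodory's theorem, some distribution $\pi'$ on at most $k$ solutions has the same such marginals as $\pi$.

For $0<r\le1/d$, let $p$ be the law of $rs+Z$, where $s\sim\pi'$ and $Z\sim N(0,I_d)$. This is a valid input for the learner. Set $\varepsilon=r^{11}$.

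Splitting off the common part of the two densities gives
$$N(\pm r,1)=(1-\tau)P_0+\tau P_\pm,\qquad\tau\le r,$$
with explicit one-dimensional laws $P_0,P_+,P_-$. We can therefore sample from $p$ as follows. Put each coordinate in a set $T$ independently with probability $\tau$. Draw coordinate $j$ from $P_0$ if $j\notin T$, and from $P_{s_j}$ if $j\in T$.

Only the restriction $s_T$ is needed. Lemma 9 supplies it unless $|T|>D$, which has probability at most $(dr)^{D+1}$. So we can simulate the learner's entire input with total variation error at most
$$(dk/\varepsilon)^a(dr)^{D+1}=(dk)^ad^{D+1}r. \tag{7}$$
The one-dimensional laws can be sampled to any polynomial number of bits in polynomial time, with negligible additional error.

### 8.4 Decoding

Let $(I,e)$ range over the constraints and their violating patterns, where $I$ is the constraint's set of bits and $e\in\{\pm1\}^I$. Define
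$$\Psi(\mu)=\sum_{(I,e)}\ \prod_{j\in I}\Big(1+e_j\frac{\sin\mu_j}{\sin r}\Big)^2\ge0.$$
If $s$ is a solution, then $\Psi(rs)=0$. Conversely, if $\Psi(\mu)<1/2$, the signs of the numbers $\sin\mu_j/\sin r$ form a solution, because a violated constraint would contribute at least 1. Computing these numbers to accuracy $1/100$ is enough.

The function $\Psi$ is a trigonometric polynomial. Its frequencies satisfy $|\omega|^2\le20$, and the absolute values of its coefficients sum to $O(mr^{-10})$. For $X\sim N(\mu,I)$ we have the debiasing identity
$$\mathbb E\,e^{i\omega\cdot X+|\omega|^2/2}=e^{i\omega\cdot\mu}.$$
So $\Psi(\mu)$ has an unbiased estimator bounded by $O(mr^{-10})$. That estimator has mean zero under $p$. If $\sum_l\hat w_lN(\hat\mu_l,I)$ is within $\varepsilon$ of $p$, it follows that
$$\sum_l\hat w_l\,\Psi(\hat\mu_l)=O(mr^{-10}\varepsilon)=O(mr). \tag{8}$$

Since $a$ and $D$ are constants, an inverse-polynomial $r$ makes (7) less than $1/10$ and (8) less than $1/2$. Run the learner on simulated samples, subject to its time bound. Decode every output mean, and accept if one of them gives a solution. Reject if the simulation fails.

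This takes polynomial time. A satisfiable system is accepted with probability greater than $1/2$, and an unsatisfiable system is never accepted. Hence $\mathrm{NP}=\mathrm{RP}$. ∎
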